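\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Spherical maximal operators]{Two-scale Covering Numbers and the Type Set of a Spherical Maximal Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_E$ be the spherical maximal operator on $\mathbb{R}^d$, $d\geq 2$, with radii in an arbitrary set $E\subseteq[1,2]$. For $p\leq q<\infty$ and $1/p+1/q<1$ we show that $M_E$ maps $L^p$ to $L^q$ if and only if $E$ satisfies an explicit covering condition involving two scales. It follows that the closure of the type set of $M_E$ is determined by the Assouad spectrum of $E$, which solves a problem of Roos and Seeger. The theorem also gives the strong type bound at the critical vertex for $E=[1,2]$. In the plane this is the bound from $L^{5/2}$ to $L^5$.

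The proof uses a sharp estimate for the planar wave equation over arbitrary sets of times. In the opposite direction, we construct Cantor sets for which the fractal local smoothing conjecture of Beltran, Roos and Seeger fails, for every $d\geq 2$ and every $2<p<2d/(d-1)$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Let $d\geq 2$ and let $\sigma$ be the normalized surface measure on the unit sphere of $\mathbb{R}^d$. For a non-empty set $E\subseteq[1,2]$ and a Schwartz function $f$, put
\[
A_tf(x)=\int f(x-t\omega)\,d\sigma(\omega),\qquad M_Ef(x)=\sup_{t\in E}|A_tf(x)|.
\]
The \textbf{type set} $\mathcal{T}_E$ consists of the points $(1/p,1/q)\in[0,1]^2$ for which $M_E$ is bounded from $L^p$ to $L^q$.

For $E=[1,2]$, the $L^p$ bounds are due to Stein \cite{St} and Bourgain \cite{B86}, and the interior of the type set was found by Schlag \cite{Sc} and Schlag and Sogge \cite{SS}. Lee \cite{Lee} obtained most of the boundary. At the vertex
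\[
Q_4=\Big(\frac{d(d-1)}{d^2+1},\frac{d-1}{d^2+1}\Big)
\]
he proved a restricted weak type bound and left the strong type bound open.

For general $E$, Seeger, Wainger and Wright \cite{SWW} showed that the critical exponent for $p=q$ depends only on the upper box dimension. Off the diagonal, local information is needed. Anderson, Hughes, Roos and Seeger \cite{AHRS} and Roos and Seeger \cite{RS} placed $\overline{\mathcal{T}_E}$ between two quadrilaterals, given by the box and quasi-Assouad dimensions. It is also shown in \cite{RS} that every closed convex set between the two occurs, and $\overline{\mathcal{T}_E}$ is computed there for finite unions of quasi-Assouad regular sets. The problem for radial functions was treated in \cite{BRSrad}. To find $\overline{\mathcal{T}_E}$ for an arbitrary $E$ is the subject of the main conjecture in Section 5 of the survey \cite{RSsurvey}. In this paper we solve that problem, and in the region $1/p+1/q<1$ we find $\mathcal{T}_E$ itself.

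\subsection{Covering numbers at two scales}

Write $N_\delta(F)$ for the least number of closed intervals of length $\delta$ needed to cover $F$. Garc\'{\i}a, Hare and Mendivil \cite{GHM}, following a suggestion of Fraser and Yu \cite{FY}, measure a set by prescribing how far the small scale lies below the large one. Their upper $\Phi$-dimension, $\overline{\dim}_\Phi E$, is the infimum of the $s$ for which
\[
N_\delta(E\cap I)\leq C(|I|/\delta)^s\quad\text{for all short intervals }I\text{ and all }\delta\leq|I|^{1+\Phi(|I|)}.
\]
Constant functions $\Phi>0$ give the upper Assouad spectrum and $\Phi=0$ gives the Assouad dimension.

In \cite{GHM} the depth of scale is a free parameter, to be fitted to the object at hand. Similarly, here each frequency and each level set of the maximal function will select a depth of its own. For the counterexample we follow \cite{GHM} in building Cantor sets which behave exceptionally only on a sparse sequence of blocks of levels.

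All depths are recorded at once by the quantities
\[
\Omega_a(\delta)=\sup_{I\subseteq[1,2],\ |I|\geq\delta}|I|^{-a}N_\delta(E\cap I),\qquad
\nu_E^\sharp(a)=\limsup_{\delta\to0}\frac{\log\Omega_a(\delta)}{\log(1/\delta)}.
\]
The second is the \textbf{Legendre--Assouad function} of \cite{BRSrad,BRS}. To finite exponents $p,q$ we attach the numbers
\begin{equation}\label{ab}
a=a(p,q)=\frac{d-1}{2}\Big(q-\frac qp-1\Big),\qquad b=b(p,q)=a+d-\frac qp .
\end{equation}
Thus $a>0$ means $1/p+1/q<1$, and $Q_4$ is the point where $a=b=1$.

\subsection{Summary of the main results}

\subsubsection{The type set}

\begin{enumerate}
\item If $p\leq q<\infty$ and $a>0$, then $M_E$ maps $L^p$ to $L^q$ if and only if
\[
N_\delta(E\cap I)\leq C|I|^a\delta^{-b}\quad\text{whenever }\delta\leq|I|\leq1.
\]
See Theorem \ref{main}.

\item The closure of $\mathcal{T}_E$ is described by the inequality $\nu_E^\sharp(a)+\max(-a,0)\leq b$. It therefore depends only on the $\Phi$-dimensions of $E$ with $\Phi$ constant. See Corollary \ref{closure} and Proposition \ref{legendre}.

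\item The operator $M_{[1,2]}$ is of strong type at $Q_4$. See Corollary \ref{vertex}.
\end{enumerate}

When $d\geq3$, statement (2) can also be deduced by interpolation from the $L^2\to L^q$ estimates of \cite{BRS}, so its substance is in the plane. To our knowledge, (1) and (3) are new in every dimension. The closest earlier results are the restricted weak type bounds at the points $a=b$ in \cite{Lee,AHRS,LRZZ}. We do not treat the boundary points with $1/p+1/q\geq1$.

\subsubsection{The wave equation}

Let $P_j$ be a Littlewood--Paley projection to frequencies of size $2^j$ and let $E_j$ be a maximal $2^{-j}$-separated subset of $E$. Beltran, Roos and Seeger \cite{BRS} conjectured that, for $p\leq q$ and $a>0$,
\begin{equation}\label{FLS}
\begin{gathered}
\Big(\sum_{t\in E_j}\|e^{it\sqrt{-\Delta}}P_jf\|_q^q\Big)^{1/q}\leq C2^{js}\|f\|_p\\
\text{whenever}\quad s>\frac{d+1}2\Big(\frac1p-\frac1q\Big)+\frac{\nu_E^\sharp(a)}q .
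\end{gathered}
\end{equation}
The case $p=q$ is their fractal local smoothing conjecture, which they proved for radial functions. They also proved the case $p=2$. Further off-diagonal cases were obtained in \cite{LRZZ} by bilinear restriction methods.

\begin{enumerate}
\setcounter{enumi}{3}
\item In the plane, (\ref{FLS}) holds for every $E$ when $0<a<1$ and $3/p-1/q>1$, in a form with no loss in the exponent. See Theorem \ref{wave}.

\item For every $d\geq2$ and $2<p=q<2d/(d-1)$, there is a Cantor set for which (\ref{FLS}) is false. See Theorem \ref{counter}.
\end{enumerate}

\subsubsection{Methods}

The main new estimate is Proposition \ref{bilinear}, which bounds the set where two transversal waves are both large. Its only geometric input is that two transversal curves meet in one point, as in Erd\H{o}s' bound for unit distances \cite{Er}. The passage from two waves to one adapts the angular decompositions of \cite{TVV,BG,Lee} and a summation device of Bourgain \cite{B85}. To sum over frequencies we show that two distant frequencies cannot be nearly extremal on the same set. This general strategy for reaching strong type bounds goes back to Christ \cite{Ch}. The counterexample uses a lattice configuration of the kind introduced by Kaufman and Mattila \cite{KM}.

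\section{Basic properties}

\subsection{Definitions and known estimates}

\begin{notation}
We write $X\lesssim Y$ if $X\leq CY$, where $C$ may depend on $d$, the exponents and fixed cutoff functions. We put $\kappa=(d-1)/2$, $\langle s\rangle=1+|s|$ and $\lambda=2^j$. Fix $\chi\in C_c^\infty(1/2,2)$ with $\chi\geq0$ and $\sum_{j\in\mathbb{Z}}\chi(2^{-j}r)=1$ for $r>0$. For $j\geq1$ let
\[
P_j=\chi(|D|/\lambda),\qquad W_t=e^{it|D|}P_j,
\]
and let $P_0=\mathrm{Id}-\sum_{j\geq1}P_j$. The product of Lebesgue measure in space and counting measure in time is denoted by $\mu$.
\end{notation}

From (\ref{ab}),
\begin{equation}\label{affine}
\frac bq=\kappa-(\kappa+1)\Big(\frac1p-\frac1q\Big),\qquad \frac{a+b}q=d-1-\frac dp+\frac1q .
\end{equation}
So $a/q$ and $b/q$ are affine functions of $(1/p,1/q)$. The level sets of $a$ are lines through $(1,0)$.

We use three standard facts; see \cite{Stbook}. Away from the origin, $\widehat\sigma(\xi)=\sum_\pm e^{\pm i|\xi|}m_\pm(\xi)$ with symbols $m_\pm$ of order $-\kappa$. If $m$ ranges over a bounded set of smooth functions supported in a fixed annulus, then
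\begin{equation}\label{disp}
\Big|\int e^{i(x\cdot\xi+t|\xi|)}m(\xi/\lambda)\,d\xi\Big|\lesssim\lambda^{\kappa+1}(\lambda^{-1}+|t|)^{-\kappa}.
\end{equation}
Finally, for $1\leq|t|\leq2$,
\begin{equation}\label{fixed}
\|W_t\|_{1\to1}\lesssim\lambda^\kappa,\qquad\|W_t\|_{2\to2}\leq1,\qquad\|W_t\|_{1\to\infty}\lesssim\lambda^{\kappa+1}.
\end{equation}
We also quote the following results on the full interval of radii.

\begin{theorem}[\cite{Sc,SS,Lee}]\label{known}
(i) If $1<p\leq q<\infty$, $a>0$, $b\geq\max(a,1)$ and $(a,b)\neq(1,1)$, then $M_{[1,2]}$ maps $L^p$ to $L^q$.

(ii) If $d=2$, $1/p+3/q=1$ and $q>14/3$, then
\[
\Big(\int_1^2\|W_tf\|_q^q\,dt\Big)^{1/q}\lesssim\lambda^{3/2-6/q}\|f\|_p .
\]
\end{theorem}

The usual link between $M_E$ and the wave equation is as follows.

\begin{lemma}\label{sobolev}
Let $\Lambda$ be the set of left endpoints of the closed dyadic subintervals of $[1,2]$ of length $1/\lambda$ which meet $E$. For $1\leq q<\infty$,
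\[
\|M_EP_jf\|_q^q\lesssim\lambda^{1-\kappa q}\int_0^{1/\lambda}\sum_\pm\sum_{t\in\Lambda+s}\|W_{\pm t}f\|_q^q\,ds .
\]
\end{lemma}

\begin{proof}
Both $A_tP_jf$ and $\lambda^{-1}\partial_tA_tP_jf$ are sums of convolutions of $W_{\pm t}f$ with kernels of $L^1$ norm $O(\lambda^{-\kappa})$. On each of the dyadic intervals $J$ apply the inequality $\sup_J|g|^q\lesssim\lambda\int_J(|g|^q+|g'/\lambda|^q)$, then sum over $J$ and integrate in $x$.
\end{proof}

As $W_{-t}f=\overline{W_t\overline f}$, only positive times need to be considered. The low frequencies are harmless, since $M_EP_0f\lesssim|f|*\langle\cdot\rangle^{-d-1}$.

\subsection{Relationship with the $\Phi$-dimensions}

Clearly $\nu_E^\sharp(a)=\overline{\dim}_BE$ for $a\leq0$. The next formula is a version of one in \cite{BRS}, and we include the short proof.

\begin{proposition}\label{legendre}
For $a>0$,
\[
\nu_E^\sharp(a)=\sup_{\Phi}\frac{a+\Phi\,\overline{\dim}_\Phi E}{1+\Phi},
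\]
where the supremum is over the constants $\Phi>0$.
\end{proposition}

\begin{proof}
If $s>\nu_E^\sharp(a)$, then $s>a$. For $\delta\leq|I|^{1+\Phi}$ this gives
\[
N_\delta(E\cap I)\leq C|I|^a\delta^{-s}\leq C(|I|/\delta)^{s+(s-a)/\Phi}.
\]
Hence the supremum is at most $s$.

Conversely, let $s$ be the supremum. Letting $\Phi\to0$ and $\Phi\to\infty$ shows that $s\geq a$ and $s\geq\overline{\dim}_BE$. Fix $n\in\mathbb{N}$, and enlarge $I$ to an interval of length $R=\delta^{i/n}$, where $0\leq i\leq n$ and $R\leq\delta^{-1/n}|I|$. We claim that $N_\delta(E\cap I)\leq C_nR^a\delta^{-s-1/n}$. For $i=0$ and $i=n$ this follows from the two inequalities just noted. Otherwise it follows from $\overline{\dim}_\Phi E\leq s+(s-a)/\Phi$ with $\Phi=n/i-1$. Thus $\nu_E^\sharp(a)\leq s+(1+a)/n$ for all $n$.
\end{proof}

\subsection{Necessary conditions}

The test functions below are those of \cite{AHRS}.

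\begin{proposition}\label{necessary}
If $M_E$ maps $L^p$ to $L^q$, with $p,q<\infty$, then there is $C$ such that $\Omega_a(\delta)\leq C\delta^{-b}$ and $N_\delta(E)\leq C\delta^{-(a+b)}$ for $0<\delta\leq1$.
\end{proposition}

\begin{proof}
By monotone convergence we may test on indicator functions of open sets. Let $I\subseteq[1,2]$ have left endpoint $r$ and length at least $\delta$, and put $\theta=(\delta/|I|)^{1/2}$. Writing $x=(x_1,x')$, let
\begin{align*}
F&=\{y:\ ||y|-r|<22\delta,\ |y'|<4\theta\},\\
G&=\{x:\ \operatorname{dist}(x_1+r,E\cap I)<\delta,\ |x'|\leq\delta/\theta\}.
\end{align*}
Then $|F|\lesssim\delta\theta^{d-1}$ and $|G|\gtrsim N_\delta(E\cap I)\delta^d\theta^{1-d}$.

Given $x\in G$, choose $t\in E\cap I$ with $|x_1+r-t|<\delta$. For a unit vector $\omega$ with $|\omega-e_1|\leq\theta$, the vector $w=x-(t-r)\omega$ satisfies $|w|\leq3\sqrt\delta$ and $|w\cdot\omega|\leq3\delta$. So $y=x-t\omega=w-r\omega$ has $||y|^2-r^2|\leq21\delta$ and $|y'|\leq3\theta$, and hence lies in $F$. Thus $M_E1_F\gtrsim\theta^{d-1}$ on $G$. The assumed bound now gives
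\[
N_\delta(E\cap I)\leq C\delta^{q/p-d}\theta^{-2a}=C|I|^a\delta^{-b}.
\]
For the second inequality, note that $M_E1_{B(0,2\delta)}\gtrsim\delta^{d-1}$ on a set of measure $\gtrsim\delta N_\delta(E)$, and use (\ref{affine}).
\end{proof}

\section{The wave equation over arbitrary sets of times}

For a finite set $\Lambda\subseteq[1,2]$ put
\[
[\Lambda]_a=\sup_{|I|\geq1/\lambda}|I|^{-a}\,\#(\Lambda\cap I).
\]

\begin{theorem}\label{wave}
Let $1<p<q<\infty$ and $a>0$. Suppose that either

(i) $p\leq2$, or

(ii) $d=2$, $a<1$ and $b<1$.

\noindent Then for all $j\geq1$ and all finite $\Lambda\subseteq[1,2]$,
\begin{equation}\label{waveest}
\Big(\sum_{t\in\Lambda}\|W_tf\|_q^q\Big)^{1/q}\lesssim\lambda^{(\kappa+1)(1/p-1/q)}[\Lambda]_a^{1/q}\|f\|_p .
\end{equation}
\end{theorem}

When $d=2$ we have $q=3+3a-b$. The condition $b<1$ then means $q>2+3a$, or equivalently $3/p-1/q>1$. Case (i) is essentially contained in \cite{AHRS,BRS}.

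\begin{proof}[Proof in case (i)]
By (\ref{fixed}), the estimate holds for $(p,q)=(1,\infty)$. Since $a$ is constant on lines through $(1,0)$, interpolation reduces us to $p=2$ and $q=2+2a/\kappa$. By (\ref{disp}) and Plancherel's theorem,
\[
\|W_tW_{t'}^*\|_{q'\to q}\lesssim\lambda^{(\kappa+1)(1-2/q)}k(t,t'),\qquad k(t,t')=(\lambda^{-1}+|t-t'|)^{-2a/q}.
\]
For each $t$ and $h>0$ we have $\#\{t'\in\Lambda:k(t,t')>h\}\lesssim[\Lambda]_ah^{-q/2}$. By the weak type form of Young's inequality \cite[Theorem 6.36]{Fo}, the symmetric kernel $k$ maps $\ell^{q'}(\Lambda)$ to $\ell^q(\Lambda)$ with norm $\lesssim[\Lambda]_a^{2/q}$. The $TT^*$ argument gives (\ref{waveest}).
\end{proof}

For the rest of this section $d=2$ and $0<a<1$.

\subsection{Two transversal waves}

Let $\phi$ be smooth on $[-1,7]$ with $\phi''\geq c_0>0$. Our constants will depend on $\phi$ only through $c_0$ and bounds for $\phi$ and its derivatives. Let $U_s$ be the unitary operator whose multiplier is $\exp(is\xi_1\phi(\xi_2/\xi_1))$ where $\xi_1>0$ and $-1\leq\xi_2/\xi_1\leq7$, and is $1$ elsewhere.

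Fix $\psi\in C_c^\infty(1/8,4)$ equal to $1$ on $[1/4,2]$, and fix $\zeta\in C_c^\infty(-1/5,6/5)$, both with values in $[0,1]$. For $n=0,\ldots,5$ put
\[
m_n(\xi)=\psi(\xi_1)\zeta(\xi_2/\xi_1-n),
\]
and let $K^n_s$ be the convolution kernel of $U_sm_n(D)$.

\begin{lemma}\label{kernel}
For all $s,s'\in\mathbb{R}$ and $z,z'\in\mathbb{R}^2$,

(i) $\|K_s^n\|_1\lesssim\langle s\rangle^{1/2}$;

(ii) if $n\geq2$, then $\int|K_s^0(y-z)||K_{s'}^n(y-z')|\,dy\lesssim\langle s\rangle^{-1/2}\langle s'\rangle^{-1/2}$.
\end{lemma}

\begin{proof}
Let $J_n=[n-1/4,n+5/4]$. Let $\gamma^n_s(y_2)$ be the minimum of $y_2w+s\phi(w)$ over $w\in J_n$ if $s\geq0$, and the maximum if $s<0$. All difference quotients of $\gamma^n_s$ lie in $J_n$. We claim that
\begin{equation}\label{pointwise}
|K_s^n(y)|\lesssim\langle s\rangle^{-1/2}\langle y_1+\gamma_s^n(y_2)\rangle^{-2}\big\langle y_2/\langle s\rangle\big\rangle^{-2}.
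\end{equation}
With $\Theta(w)=y_1+y_2w+s\phi(w)$ we have
\[
K_s^n(y)=(2\pi)^{-2}\iint e^{ir\Theta(w)}\zeta(w-n)\psi(r)r\,dw\,dr .
\]

First suppose that $|s|\geq1$ and that $\Theta'(w_0)=0$ for some $w_0\in J_n$. Then $|y_2|\lesssim|s|$ and $\Theta(w_0)=y_1+\gamma^n_s(y_2)$. By stationary phase, the integral in $w$ equals $e^{ir\Theta(w_0)}$ times a function whose derivatives in $r$, of each order $\geq0$, are $O(|s|^{-1/2})$. Two integrations by parts in $r$ give (\ref{pointwise}).

In all other cases $|K^n_s(y)|\lesssim(1+|y|+|s|)^{-5}$, which is stronger than (\ref{pointwise}). For $|s|<1$ this is clear. For $|s|\geq1$, the function $\Theta'$ has no zero in $J_n$ and $|\Theta''|\gtrsim|s|$, so $|\Theta'|\gtrsim|y_2|+|s|$ on the support of the integrand. We integrate by parts in $r$ if $|y_1|$ exceeds a large multiple of $|y_2|+|s|$, and in $w$ otherwise. This proves the claim.

Part (i) follows by integration. For (ii), discard the last factor in (\ref{pointwise}) and integrate in $y_1$. This leaves $\langle s\rangle^{-1/2}\langle s'\rangle^{-1/2}\int\langle H(y_2)\rangle^{-2}dy_2$, where
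\[
H(y_2)=\gamma^n_{s'}(y_2-z_2')-\gamma^0_s(y_2-z_2)+z_1-z_1'.
\]
All difference quotients of $H$ are at least $1/2$, so the integral is bounded.
\end{proof}

\begin{proposition}\label{bilinear}
Let $\Sigma\subseteq\mathbb{R}$ be finite, with $\#(\Sigma\cap I)\leq A|I|^a$ whenever $|I|\geq1$. Let $n_1=0$ and $2\leq n_2\leq5$. For $i=1,2$ suppose that $\widehat{g_i}$ is supported where $1/4\leq\xi_1\leq2$ and $-1/10\leq\xi_2/\xi_1-n_i\leq11/10$. Then for $h>0$ the set
\[
X=\{(y,s)\in\mathbb{R}^2\times\Sigma:\ |U_sg_1(y)|>h\text{ and }|U_sg_2(y)|>h\}
\]
satisfies
\[
\mu(X)\lesssim Ah^{-2-2a}\big(\|g_1\|_2^2+\|g_2\|_2^2\big)^{1+a}.
\]
\end{proposition}

\begin{proof}
We may assume $\|g_1\|_2^2+\|g_2\|_2^2=1$. Take $\zeta=1$ on $[-1/10,11/10]$, so that $m_{n_i}=1$ on the support of $\widehat{g_i}$.

Each time slice $X_s$ has measure at most $h^{-2}$. Fix $\eta\in\{1,1/2,1/4,\ldots\}$ and put
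\[
V=\eta h^{-2},\qquad\Sigma'=\{s\in\Sigma:V/2<|X_s|\leq V\},\qquad L=\#\Sigma'.
\]
These slices contribute at most $h^{-2}\eta L$ to $\mu(X)$. As we can sum a geometric series in $\eta$, it is enough to prove, when $L>0$, that
\begin{equation}\label{goal}
\eta L\lesssim Ah^{-2a}\eta^{a(1-a)}.
\end{equation}
From now on $s$ and $s'$ range over $\Sigma'$. Put
\[
S=\max_s\sum_{s'}\min\Big(1,\frac{V^{1/2}}{\langle s-s'\rangle^{1/2}}\Big).
\]

\smallskip
\textbf{One of the two waves has small long-range interactions:}

Let
\[
F_i(y,s)=\sum_{s':\,\langle s-s'\rangle>V}|K^{n_i}_{s-s'}|*1_{X_{s'}}(y).
\]
Lemma \ref{kernel}(ii) gives
\[
\int F_1(y,s)F_2(y,s)\,dy\lesssim\Big(V\sum_{s':\,\langle s-s'\rangle>V}\langle s-s'\rangle^{-1/2}\Big)^2\leq VS^2 .
\]
By the Cauchy--Schwarz inequality, $\int_{X_s}\min(F_1,F_2)\,dy\lesssim VS$. For one of the two indices $i$, the equality $F_i=\min(F_1,F_2)$ holds on a set $Y\subseteq X\cap(\mathbb{R}^2\times\Sigma')$ with $\mu(Y)\geq VL/4$. For this index,
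\begin{equation}\label{far}
\int_YF_i\,d\mu\lesssim VLS .
\end{equation}

\smallskip
\textbf{Duality:}

Let $c_s=1_{Y_s}U_sg_i/|U_sg_i|$ and $H=\sum_sU_{-s}c_s$. Then $h\mu(Y)\leq\langle g_i,H\rangle$. Since $m_{n_i}$ is non-negative and equals $1$ on the support of $\widehat{g_i}$,
\[
h^2\mu(Y)^2\leq\langle m_{n_i}(D)H,H\rangle=\sum_{s,s'}\langle K^{n_i}_{s-s'}*c_{s'},c_s\rangle .
\]
There are at most $LS$ terms with $\langle s-s'\rangle\leq V$, and each has modulus at most $V$ by Plancherel's theorem. The sum of the other terms is bounded by (\ref{far}). Hence $h^2V^2L^2\lesssim VLS$. In other words, $\eta L\leq C_1S$ for a constant $C_1\geq1$.

\smallskip
\textbf{Counting the times:}

The terms of $S$ with $\langle s-s'\rangle>(2C_1/\eta)^2V$ add up to at most $\eta L/(2C_1)$, so they can be absorbed on the left. For every $T>0$, the number of $s'$ with $\langle s-s'\rangle\leq T$ is $O(AT^a)$. Splitting the remaining terms dyadically, and using $a-1/2\leq a^2/2$, we get
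\[
\eta L\lesssim\sum_{k:\,1\leq2^k\lesssim\eta^{-2}}2^{-k/2}A(2^kV)^a\lesssim AV^a\eta^{-a^2}.
\]
This is (\ref{goal}).
\end{proof}

\subsection{The planar estimate}

\begin{proof}[Proof of Theorem \ref{wave} in case (ii)]
We will show that if $|f|\leq1_F$ and $h>0$, then
\begin{equation}\label{rwt}
\mu\{(x,t)\in\mathbb{R}^2\times\Lambda:|W_tf(x)|>h\}\lesssim[\Lambda]_a\lambda^{3a/2}h^{-2-3a}|F|^{1+a}.
\end{equation}
This is the restricted weak type form of (\ref{waveest}) at $q=2+3a$, $q/p=1+a$. Real interpolation with the $L^1\to L^\infty$ bound then gives (\ref{waveest}) for the same $a$ and all $q>2+3a$, as required.

Apply a fixed smooth angular partition of unity to $P_jf$ and rotate. It then suffices to prove (\ref{rwt}) with $W_tf$ replaced by $u=e^{it|D|}g$, where $\widehat g$ is supported in
\[
\{\lambda/4\leq\xi_1\leq2\lambda,\ 1/4\leq\xi_2/\xi_1\leq3/4\}
\]
and
\[
\|g\|_\infty\lesssim1,\qquad\|g\|_2^2\lesssim|F|,\qquad|u|\lesssim\lambda^{3/2}|F|\quad(1\leq t\leq2).
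\]

\smallskip
\textbf{Rescaling:}

Let $\varrho(v)=\sqrt{1+v^2}$, $v_0\in[0,1]$ and $0<\theta\leq1$. The function
\[
\phi(w)=\theta^{-2}\big(\varrho(v_0+\theta w)-\varrho(v_0)-\theta w\varrho'(v_0)\big)
\]
satisfies the assumptions of the previous subsection, uniformly in $v_0$ and $\theta$. Put $\xi_1=\lambda\tilde\xi_1$, $\xi_2=\lambda(v_0\tilde\xi_1+\theta\tilde\xi_2)$ and
\[
y_1=\lambda(x_1+v_0x_2+t\varrho(v_0)),\qquad y_2=\lambda\theta(x_2+t\varrho'(v_0)),\qquad s=\lambda\theta^2t .
\]
Then
\begin{equation}\label{rescale}
x\cdot\xi+t|\xi|=y\cdot\tilde\xi+s\tilde\xi_1\phi(\tilde\xi_2/\tilde\xi_1),\qquad dy=\lambda^2\theta\,dx .
\end{equation}

\smallskip
\textbf{Angular decomposition:}

Choose a non-negative $\zeta_0\in C_c^\infty(-1/10,11/10)$ whose integer translates sum to $1$, and let $k_0\geq0$ be an integer to be specified. For a dyadic interval $J=[l2^{-k_0},(l+1)2^{-k_0})\subseteq[0,1)$, define $g_J$ by
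\[
\widehat{g_J}(\xi)=\zeta_0(2^{k_0}\xi_2/\xi_1-l)\,\widehat g(\xi).
\]
For a longer dyadic interval $J\subseteq[0,1)$, let $g_J$ be the sum of these pieces over its subintervals. Put $u_J=e^{it|D|}g_J$. Then $u=u_{[0,1)}$, and $\sum_{|J|=2^{-k}}\|g_J\|_2^2\leq\|g\|_2^2$ for each $k\leq k_0$. By (\ref{rescale}) and Lemma \ref{kernel}(i), with $\zeta=\zeta_0$, there is a constant $C_2$ such that
\begin{equation}\label{narrow}
|u_J|\leq C_2(1+\lambda^{1/2}2^{-k_0})\quad\text{if }|J|=2^{-k_0}.
\end{equation}

For $1\leq k\leq k_0$ let $B_k$ be the pointwise maximum of $\min(|u_J|,|u_{J'}|)$ over the pairs with $|J|=2^{-k}$ and $J'=J+n2^{-k}$, $2\leq n\leq5$. An empty maximum is $0$. We claim that
\begin{equation}\label{broad}
|u|\leq3\max_{|J|=2^{-k_0}}|u_J|+5\sum_{k=1}^{k_0}B_k .
\end{equation}
To see this, fix a point and start from $[0,1)$. Suppose that at most three consecutive intervals of length $2^{-k+1}$ have been retained. Among their children, retain one for which $|u_J|$ is largest, together with those children adjacent to it. At most five children are discarded, and each of them satisfies $|u_{J'}|\leq B_k$. Continuing to level $k_0$ proves (\ref{broad}).

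Now apply (\ref{rescale}) to a pair $J,J'$ as above, with $\theta=2^{-k}$ and $v_0$ the left endpoint of $J$. The set $\Sigma=\lambda\theta^2\Lambda$ satisfies the hypothesis of Proposition \ref{bilinear} with $A=[\Lambda]_a(\lambda\theta^2)^{-a}$. Measures and squared $L^2$ norms are both multiplied by $\lambda^2\theta$. Summing over the pairs, we obtain for all $h'>0$
\begin{equation}\label{Bk}
\mu\{B_k>h'\}\lesssim[\Lambda]_a(\lambda2^k)^a(h')^{-2-2a}|F|^{1+a}.
\end{equation}

\smallskip
\textbf{Conclusion:}

First suppose $h\leq12C_2$. We may assume $\lambda^{3/2}|F|/h\gtrsim1$, for otherwise the level set is empty. Since $\#\Lambda\leq[\Lambda]_a$, Chebyshev's inequality gives
\[
\mu\{|u|>h\}\lesssim[\Lambda]_ah^{-2}|F|\lesssim[\Lambda]_ah^{-2}|F|\big(\lambda^{3/2}|F|/h\big)^a .
\]
As $h\lesssim1$, this implies (\ref{rwt}).

If $h>12C_2$, take the least $k_0\geq0$ with $\lambda^{1/2}2^{-k_0}\leq h/(12C_2)$. By (\ref{narrow}), the first term in (\ref{broad}) is at most $h/2$. If $k_0=0$, the level set is empty. Otherwise $2^{k_0}\lesssim\lambda^{1/2}/h$. Moreover, for a small $c>0$, the inequality $|u|>h$ forces $B_k>ch2^{-a(k_0-k)/5}$ for some $k$. By (\ref{Bk}),
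\[
\mu\{|u|>h\}\lesssim[\Lambda]_a\lambda^ah^{-2-2a}|F|^{1+a}\sum_{k\leq k_0}2^{ak}2^{4a(k_0-k)/5}.
\]
The sum is $O(2^{ak_0})=O(\lambda^{a/2}h^{-a})$, and (\ref{rwt}) follows.
\end{proof}

\section{The type set}

\subsection{The characterization}

\begin{theorem}\label{main}
Let $d\geq2$, let $E\subseteq[1,2]$ be non-empty, and let $1<p\leq q<\infty$ with $1/p+1/q<1$. Then $M_E$ maps $L^p(\mathbb{R}^d)$ to $L^q(\mathbb{R}^d)$ if and only if there is a constant $C$ such that
\begin{equation}\label{cond}
N_\delta(E\cap I)\leq C|I|^a\delta^{-b}
\end{equation}
for all intervals $I\subseteq[1,2]$ and all $0<\delta\leq|I|$.
\end{theorem}

Necessity was shown in Proposition \ref{necessary}. Until the end of the proof we assume (\ref{cond}), and we allow constants to depend on $C$. Taking $|I|=\delta$ shows that $b\geq a$. If $b>1$, or if $b=1>a$, then Theorem \ref{known}(i) applies. So we may suppose that
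\[
0<a\leq b<1\quad\text{or}\quad a=b=1 .
\]
In both cases $q/p=d+a-b>1$, and so $q>\max(p,2)$.

It is enough to bound $f\mapsto A_{t(x)}f(x)$ uniformly over measurable functions $t(\cdot)$ taking finitely many values in $E$. Fix such a function and put
\[
T_jf(x)=A_{t(x)}P_jf(x),\qquad e(p_1,q_1)=\frac{b-b(p_1,q_1)}{q_1}.
\]
The function $e$ is affine in $(1/p_1,1/q_1)$, and $e(p,q)=0$.

\begin{lemma}\label{line}
If $a(p_1,q_1)=a$ and $(p_1,q_1)$ is close enough to $(p,q)$, then
\[
\|T_j\|_{p_1\to q_1}\lesssim\lambda^{e(p_1,q_1)}.
\]
Consequently, the $T_j$ are uniformly bounded from $L^p$ to the Lorentz space $L^{q,p}$.
\end{lemma}

\begin{proof}
If $d\geq3$, then $q/p\geq2+a$ and $q\leq q/p+1+a$, so $p<2$. Thus Theorem \ref{wave} applies at $(p_1,q_1)$ unless $d=2$ and $a=b=1$. The sets in Lemma \ref{sobolev} satisfy $[\Lambda+s]_a\lesssim\Omega_a(1/\lambda)\lesssim\lambda^b$, and the estimate follows from that lemma and (\ref{affine}). In the exceptional case we use Theorem \ref{known}(ii) in place of Theorem \ref{wave}. It gives the exponent $1-5/q_1=e(p_1,q_1)$. The last statement follows by real interpolation between points on either side of $(p,q)$.
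\end{proof}

\subsection{The depth selected by a level set}

For a set $G\subseteq\mathbb{R}^d$ of finite positive measure, define
\[
\ell_j(G)=\big(2^{j(\kappa+1-b)}|G|\big)^{1/(a+\kappa)},\qquad\Delta_j(x,x')=2^{-j}+|t(x)-t(x')|.
\]
The next lemma says that if $T_j$ is nearly extremal on $G$, then many pairs of radii used on $G$ are at distance roughly $\ell_j(G)$.

\begin{lemma}\label{depth}
There is $K\geq1$ with the following property. If $\|f\|_p=1$ and $|T_jf|\geq\varepsilon|G|^{-1/q}$ on $G$, then for every $\ell>0$,
\begin{equation}\label{depthineq}
\varepsilon^K\lesssim\Big(\frac{\ell}{\ell_j(G)}\Big)^a+\frac1{|G|^2}\iint_{(G\times G)\cap\{\Delta_j>\ell\}}\Big(\frac{\ell_j(G)}{\Delta_j(x,x')}\Big)^\kappa dx\,dx' .
\end{equation}
\end{lemma}

\begin{proof}
Let $g=1_GT_jf/|T_jf|$, and let $q_0=2+2a/\kappa$, so that $a(2,q_0)=a$. Since $a/(a+\kappa)=1-2/q_0$, the definition of $\ell_j(G)$ gives
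\begin{equation}\label{Z}
Z:=\lambda^{b-2\kappa}\ell_j(G)^a|G|=\lambda^{1-\kappa}\ell_j(G)^{-\kappa}|G|^2=\lambda^{2e(2,q_0)}|G|^{2/q_0'}.
\end{equation}
Choose $(p_1,q_1)$ as in Lemma \ref{line} and $\vartheta\in(0,1]$ such that
\[
(1/p,1/q)=\vartheta(1/2,1/q_0)+(1-\vartheta)(1/p_1,1/q_1).
\]
By duality, H\"older's inequality and Lemma \ref{line},
\[
\varepsilon|G|^{1/q'}\leq\|T_j^*g\|_{p'}\leq\|T_j^*g\|_2^\vartheta\|T_j^*g\|_{p_1'}^{1-\vartheta}\lesssim\big(\|T_j^*g\|_2^2/Z\big)^{\vartheta/2}|G|^{1/q'}.
\]
The powers of $\lambda$ cancel because $e$ is affine and $e(p,q)=0$. Thus $\varepsilon^K\lesssim\|T_j^*g\|_2^2/Z$ with $K=2/\vartheta$.

It remains to bound $\|T_j^*g\|_2^2$. By (\ref{disp}) and the expansion of $\widehat\sigma$, the kernel of $T_jT_j^*$ is $O(\lambda^{1-\kappa}\Delta_j^{-\kappa})$. If $\ell<1/\lambda$, then $\Delta_j>\ell$ everywhere, and this bound and (\ref{Z}) finish the proof.

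If $\ell\geq1/\lambda$, partition $\mathbb{R}$ into intervals $I$ of length $\ell$, and let $g_I$ be the restriction of $g$ to $\{x:t(x)\in I\}$. Lemma \ref{sobolev} with $q=2$, applied to $E\cap I$, gives by duality
\[
\|T_j^*g_I\|_2^2\lesssim\lambda^{-2\kappa}N_{1/\lambda}(E\cap I)\|g_I\|_2^2\lesssim\lambda^{b-2\kappa}\ell^a\|g_I\|_2^2 .
\]
So the terms $\langle T_j^*g_I,T_j^*g_{I'}\rangle$ with $I,I'$ equal or adjacent contribute $O(\lambda^{b-2\kappa}\ell^a|G|)$. In the other terms $\Delta_j>\ell$, and we use the kernel bound. Dividing by $Z$ gives (\ref{depthineq}).
\end{proof}

Since $\ell_j(G)$ grows geometrically with $j$, one set cannot suit two distant frequencies.

\begin{proposition}\label{orth}
There is $c>0$ such that for all $j,k\geq1$,
\[
\|T_jf\cdot T_k\tilde f\|_{q/2}\lesssim2^{-c|j-k|}\|f\|_p\|\tilde f\|_p .
\]
\end{proposition}

\begin{proof}
Assume $j\leq k$ and $\|f\|_p=\|\tilde f\|_p=1$. Put $u=|T_jf|$, $v=|T_k\tilde f|$ and $\varepsilon_0=\|uv\|_{L^{q/2,\infty}}$, which we may take to be positive. By Lemma \ref{line} and H\"older's inequality in Lorentz spaces, $\|uv\|_{L^{q/2,p/2}}\lesssim1$. Hence $\|uv\|_{q/2}\lesssim\varepsilon_0^{1-p/q}$, and it suffices to prove that $\varepsilon_0$ decays exponentially in $k-j$.

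There is a set $G_0$ of finite positive measure on which $uv\geq\frac12\varepsilon_0|G_0|^{-2/q}$. By Chebyshev's inequality, $u,v\lesssim|G_0|^{-1/q}$ on a subset $G$ with $|G|\geq|G_0|/2$. Therefore
\[
u,v\geq\varepsilon|G|^{-1/q}\quad\text{on }G,
\]
where $\varepsilon\leq1$ is a fixed multiple of $\varepsilon_0$.

Apply Lemma \ref{depth} to $T_jf$ with $\ell=c_1\varepsilon^{K/a}\ell_j(G)$, and put $L=c_1^{-1}\varepsilon^{-K/\kappa}\ell_j(G)$. If $c_1$ is small, the first term of (\ref{depthineq}) and the part of the integral where $\Delta_j>L$ can both be absorbed on the left. On the rest, the integrand is $O(\varepsilon^{-K\kappa/a})$. So the pairs in $G\times G$ with $\Delta_j\leq L$ have measure $\gtrsim\varepsilon^{K+K\kappa/a}|G|^2$. By Fubini's theorem there is $x_0$ such that
\[
G'=\{x\in G:\Delta_j(x,x_0)\leq L\}\quad\text{satisfies}\quad|G'|\gtrsim\varepsilon^{K+K\kappa/a}|G| .
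\]

Since $k\geq j$, we have $\Delta_k\leq2L$ on $G'\times G'$. Also $v\geq\varepsilon'|G'|^{-1/q}$ on $G'$, where $\varepsilon'=\varepsilon(|G'|/|G|)^{1/q}$. Apply Lemma \ref{depth} to $T_k\tilde f$ and $G'$, with $\ell=2L$. The integral vanishes, and we are left with
\[
(\varepsilon')^{K/a}\lesssim\frac{L}{\ell_k(G')}\lesssim\varepsilon^{-K/\kappa}\Big(2^{-(k-j)(\kappa+1-b)}\frac{|G|}{|G'|}\Big)^{1/(a+\kappa)}.
\]
As $\kappa+1-b>0$, a fixed power of $\varepsilon$ is $O(2^{-(k-j)})$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{main}]
For $j\geq1$ let $f_j=(P_{j-1}+P_j+P_{j+1})f$, $c_j=\|f_j\|_p$ and $u_j=|T_jf|=|T_jf_j|$. Since $q\geq\max(p,2)$, Littlewood--Paley theory gives $\sum_jc_j^q\lesssim\|f\|_p^q$.

Fix an integer $n\geq q$. Then $(\sum u_j)^q\leq(\sum u_j^{q/n})^n$. Expand the power and apply H\"older's inequality, keeping the lowest and highest frequencies together. By Proposition \ref{orth},
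\begin{align*}
\Big\|\sum_ju_j\Big\|_q^q&\lesssim\sum_{j_1\leq\cdots\leq j_n}\|u_{j_1}u_{j_n}\|_{q/2}^{q/n}\prod_{1<i<n}\|u_{j_i}\|_q^{q/n}\\
&\lesssim\sum_{j_1\leq\cdots\leq j_n}2^{-cq(j_n-j_1)/n}\sum_{i=1}^nc_{j_i}^q .
\end{align*}
Once $i$ and $j_i$ are fixed, at most $(2m+1)^{n-1}$ tuples have $j_n-j_1=m$. Hence the last expression is $O(\sum_jc_j^q)$. Together with the bound for $M_EP_0$, this proves the theorem.
\end{proof}

\subsection{Consequences}

Condition (\ref{cond}) holds for every $E$ when $a=b=1$, so we have the following.

\begin{corollary}\label{vertex}
For every $d\geq2$, the point $Q_4$ belongs to $\mathcal{T}_{[1,2]}$. In particular, $M_{[1,2]}$ maps $L^{5/2}(\mathbb{R}^2)$ to $L^5(\mathbb{R}^2)$.
\end{corollary}

\begin{corollary}\label{closure}
For every $d\geq2$ and every non-empty $E\subseteq[1,2]$, the set $\overline{\mathcal{T}_E}$ is the closure of
\[
\big\{(1/p,1/q):\ 1<p<q<\infty,\ \ \nu_E^\sharp(a)+\max(-a,0)\leq b\big\}.
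\]
\end{corollary}

\begin{proof}
For $1<p<q<\infty$ put $\Psi=(\nu_E^\sharp(a)+\max(-a,0)-b)/q$. If $\Psi>0$, then $M_E$ is unbounded by Proposition \ref{necessary}. If $\Psi<0$ and $a>0$, it is bounded by Theorem \ref{main}.

Suppose $\Psi<0$ and $a\leq0$, so that $\overline{\dim}_BE<a+b$. Interpolating the bounds (\ref{fixed}) gives $\|W_t\|_{p\to q}\lesssim\lambda^{\kappa-(a+b)/q}$. By Lemma \ref{sobolev},
\[
\|M_EP_j\|_{p\to q}^q\lesssim\lambda^{-(a+b)}N_{1/\lambda}(E).
\]
This decays geometrically in $j$, so $M_E$ is again bounded.

The function $\nu_E^\sharp$ is convex, being an upper limit of convex functions. Since $a/q$ and $b/q$ are affine, $\Psi$ is convex in $(1/p,1/q)$. It is negative on the non-empty open set where $a>0$ and $b>\max(a,1)$. Hence $\{\Psi\leq0\}$ and $\{\Psi<0\}$ have the same closure. Finally, $\mathcal{T}_E$ is convex by interpolation, and it lies in $\{p\leq q\}$ by translation invariance. So it has the same closure as its interior, which is contained in $\{\Psi\leq0\}$.
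\end{proof}

\begin{remark}
The constant depths determine $\overline{\mathcal{T}_E}$, but the boundary also depends on shallower ones. Take a translate $E\subseteq[1,2]$ of one of the Cantor sets of \cite[Section 3]{GHM} whose quasi-Assouad dimension $\gamma>0$ is less than its Assouad dimension. By Proposition \ref{legendre}, $\nu_E^\sharp(\gamma)=\gamma$, so the point $a=b=\gamma$ is in $\overline{\mathcal{T}_E}$. It is not in $\mathcal{T}_E$, because (\ref{cond}) would make the Assouad dimension at most $\gamma$.
\end{remark}

\section{A Cantor set for which fractal local smoothing fails}

Some restriction on the exponents in Theorem \ref{wave} is needed. On the diagonal $a(p,p)=\kappa(p-2)$, and this lies in $(0,1)$ exactly when $2<p<2d/(d-1)$.

\begin{theorem}\label{counter}
Let $d\geq2$, $2<p<2d/(d-1)$ and $a=a(p,p)$. There is a Cantor set $E\subseteq[1,2]$ with the following property. For infinitely many $j$, and for every maximal $2^{-j}$-separated set $E_j\subseteq E$, there is a Schwartz function $f\neq0$ with
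\[
\sum_{t\in E_j}\|W_tf\|_p^p\gtrsim\lambda^{\nu_E^\sharp(a)+(1-a)(p-2)/16}\|f\|_p^p .
\]
In particular, (\ref{FLS}) fails for $q=p$.
\end{theorem}

\begin{proof}
Put $\beta=(1+a)/2$ and $\eta=(1-a)/4$, so that $2\eta=1-\beta=\beta-a<1/2$. The set will branch at rate $\beta$, except that its binary digits are frozen on sparse blocks of levels. These blocks are too short to affect $\nu_E^\sharp(a)$.

\smallskip
\textbf{Construction of the set:}

For $i\geq1$ let $r_i=4^i$ and $m_i=\lfloor\eta r_i\rfloor$. Call the integers in $(r_i-2m_i,r_i]$ the $i$-th block. We define $D\subseteq\mathbb{N}$ inductively, writing $D(k)=\#(D\cap[1,k])$. An integer $k$ belongs to $D$ if it is in no block and $D(k-1)<\beta k$.

Let $E$ consist of the numbers $1+\sum_{k\geq1}e_k2^{-k}$, where $e_k\in\{0,1\}$ is arbitrary for $k\in D$, where $e_k=1$ if $k=r_i-m_i$ for some $i$ with $m_i\geq1$, and where $e_k=0$ otherwise.

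\smallskip
\textbf{Computation of $\nu_E^\sharp(a)$:}

Clearly $D(k)\leq\beta k+1$. The deficit $\max(\beta k-D(k),0)$ grows by at most $1$ at each level in a block. At any other level it becomes $0$ or falls by $1-\beta$. We have $2m_i\leq(1-\beta)r_i$, and the next block begins after level $2r_i$. By induction, the deficit is $0$ just before each block and at each level $2r_i$, and it is always at most $2\eta k$. Thus
\[
ak\leq D(k)\leq\beta k+1,\qquad D(2r_i)\geq2\beta r_i .
\]
If $|I|$ is comparable to $2^{-l}$ and $k\geq l$, then
\[
N_{2^{-k}}(E\cap I)\lesssim2^{D(k)-D(l)}\lesssim|I|^a2^{\beta k}.
\]
On the other hand, $\#E_j\gtrsim\lambda^\beta$ when $j=2r_i$. Hence $\nu_E^\sharp(a)=\beta$.

\smallskip
\textbf{Construction of the function:}

Fix a large $i$ and put $j=2r_i$, $\rho=2^{-r_i}=\lambda^{-1/2}$ and $Q=2^{m_i}$. The digits in the $i$-th block show that
\begin{equation}\label{digits}
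E\subseteq Q^2\rho\,\mathbb{Z}+Q\rho+[0,\rho].
\end{equation}
For $z\in\rho\mathbb{Z}^d\cap[0,1)^d$, let $l_z\in\{0,\ldots,Q-1\}$ be the residue of $z_1/\rho$ modulo $Q$. Choose a unit vector $\omega_z$ with first coordinate $l_z/Q$. By (\ref{digits}), for every $t\in E$ the first coordinate of $z-t\omega_z$ is within $\rho$ of $Q\rho\,\mathbb{Z}$.

Fix a non-zero Schwartz function $\varphi$ such that $\widehat\varphi\geq0$ is supported in $B(0,c)$, with $c$ small. Put
\[
f_z(x)=e^{i\lambda\omega_z\cdot(x-z)}\varphi\big((x-z)/\rho\big),\qquad f=\sum_z\pm f_z,
\]
where the signs are random and independent. The function $\sum_z|f_z|^2$ is $O(1)$ and has integral $O(1)$. So $\mathbb{E}\|f\|_p^p\lesssim1$ by Khintchine's inequality.

\smallskip
\textbf{Verification of the lower bound:}

On the support of $\widehat{f_z}$ write $\xi=\lambda\omega_z+w/\rho$, with $|w|\leq c$. Then $|\xi|=\lambda+\omega_z\cdot w/\rho+O(c^2)$, and $\chi(|\xi|/\lambda)\geq1/2$ because $\chi(1)=1$. Up to a term independent of $w$, the phase in the Fourier integral for $W_tf_z(x)$ is
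\[
(x-z+t\omega_z)\cdot w/\rho+O(c^2).
\]
It follows that $|W_tf_z|\gtrsim1$ on the ball $B(z-t\omega_z,\rho)$.

Let $t\in E$ and let $S_t$ be the sum of the indicator functions of these balls. Then $\int S_t\gtrsim1$. The support of $S_t$ lies in a fixed bounded set and in $\{x:\operatorname{dist}(x_1,Q\rho\,\mathbb{Z})\leq2\rho\}$, so it has measure $O(1/Q)$. By the inequalities of Jensen and H\"older,
\[
\mathbb{E}\|W_tf\|_p^p\geq\int\Big(\sum_z|W_tf_z|^2\Big)^{p/2}\gtrsim\int S_t^{p/2}\gtrsim Q^{p/2-1}.
\]
Since $Q\gtrsim\lambda^{\eta/2}$, summing over $t\in E_j$ gives
\[
\mathbb{E}\sum_{t\in E_j}\|W_tf\|_p^p\gtrsim\lambda^{\beta+\eta(p-2)/4}\,\mathbb{E}\|f\|_p^p .
\]
Some choice of signs gives the required function.
\end{proof}

\begin{remark}
For $p=q\geq2d/(d-1)$ we have $\nu_E^\sharp(a)=a$ for all $E$, and (\ref{FLS}) reduces to the classical local smoothing conjecture. In the plane that is a theorem of Guth, Wang and Zhang \cite{GWZ}. So for $d=2$ and $p>2$, the fractal local smoothing estimate holds for all sets $E$ precisely when $p\geq4$. We do not know the full range of pairs $p<q$ for which (\ref{FLS}) holds for all $E$, nor whether the case $p=q$ is true for Ahlfors regular sets.
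\end{remark}

\end{document}
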